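\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=1.0in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\GL}{\operatorname{GL}}

\title[Manin's Conjecture in Characteristic Larger than the Degree]{Smooth Hypersurfaces Violating Manin's Conjecture\\ in Characteristic Larger than the Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the thin set form of Manin's conjecture over global function fields fails for smooth Fano hypersurfaces of degree $d$ in characteristic $p>d$. Whichever thin set is removed, inseparable covers included, the remaining points of height at most $B$ outnumber the prediction by a power of $B$. There are such hypersurfaces for every prime $p\geq 43$, and $p$ can exceed $d^{2-\varepsilon}$. The excess points lie on a covering family of Veronese varieties that lifts to no finite cover. Finally, we explain why no smooth Fano hypersurface has a covering family of this kind once $p\geq d^2-2d$.
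\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $K$ be the function field of a curve over a finite field of characteristic $p$, and let $X\subset \PP^n_K$ be a smooth hypersurface of degree $d\leq n$, with $n\geq 4$. How many rational points of bounded height should $X$ have?

Counting unknowns and equations suggests about $B^{n+1-d}$ points of height at most $B$. This guess can be spoiled by special subvarieties, such as a large linear space lying in $X$. {\it Manin's conjecture} \cite{FMT}, \cite{BM} predicts that it becomes correct after an exceptional set is discarded. For Fano varieties in general, Batyrev and Tschinkel showed that discarding a closed set is not enough \cite{BT}, and Peyre proposed to discard a {\it thin set}, which may also contain the points coming from finitely many covers \cite{Peyre}. Write $N(X\setminus Z,B)$ for the number of points of $X(K)\setminus Z$ of height at most $B$. Then a weak consequence of the conjecture is that there is a thin set $Z$ with
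\begin{equation}\label{manin}
N(X\setminus Z,B)\ll_{\varepsilon} B^{\,n+1-d+\varepsilon}\qquad\text{for all }\varepsilon>0.
\end{equation}

Over function fields, the usual safeguard against the peculiarities of characteristic $p$ is to assume that $p>d$. Under this assumption the circle method confirms the prediction when $n$ is exponentially large in $d$ \cite{Lee}. The same assumption underlies the related results on spaces of rational curves in \cite{BrowningSawin} and \cite{Mishra}. Is it enough for all smooth Fano hypersurfaces?

We show that it is not, even if inseparable covers are allowed in the definition of a thin set.

\begin{theorem}\label{main}
Let $K$ be a global function field of characteristic $p$. Let $d$ and $m$ be integers with $4\leq d<p$ and $p+1=m(d-1)$. Let $s\geq 3$ and $\ell\geq 0$, put $n=6s+\ell-1$, and let $X\subset\PP^n_K$ be a smooth hypersurface defined by a form
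\begin{equation}\label{equation}
F=a_1x_1^{d-1}+\dots+a_{3s}x_{3s}^{d-1}+G(a_1,\dots,a_{3s},y_1,\dots,y_\ell),
\end{equation}
where $G$ is a form of degree $d$ over $K$. Then for every thin set $Z\subset X(K)$,
$$
N(X\setminus Z,B)\gg B^{(s-1)/m}\qquad\text{as }B\to\infty .
$$
In particular, if $1\leq n+1-d<\frac{s-1}{m}$, then $X$ is Fano, $X(K)$ is not thin, and (\ref{manin}) fails for every thin set $Z$.
\end{theorem}

Smooth hypersurfaces of this shape always exist. We may take $G=\sum a_i^d+\sum y_l^d$, because the two partial derivatives of $ax^{d-1}+a^d$ vanish together only at the origin when $p>d$. For example, in characteristic $43$ the hypersurface
$$
\sum_{i=1}^{12}\left(a_ix_i^{22}+a_i^{23}\right)=0
$$
in $\PP^{23}$ has $\gg B^{3/2}$ points outside any thin set, where the conjecture predicts about $B$. More generally, the choices $m=2$, $n=d$ and $s=\lfloor (d+1)/6\rfloor$ give:

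\begin{corollary}\label{allp}
For every prime $p\geq 43$, there is a smooth hypersurface of degree $d=\frac{p+3}{2}$ in $\PP^d_{\FF_p}$ for which (\ref{manin}) fails for every thin set, over every global function field of characteristic $p$.
\end{corollary}

Theorem \ref{main} rests on two geometric results. Theorem \ref{family} produces a family of $m$-th Veronese images of $\PP^{s-2}$ in $X$, parametrized by an open set in affine space. These carry the excess points. The main point is Theorem \ref{closed}: this family sweeps out $X$, and it lifts to no cover of $X$ of degree greater than one. The count itself is carried out in Section \ref{counting}.

In Section \ref{geometry} we ask how large the characteristic can be. Proposition \ref{largep} gives counterexamples with $p>d^{2-\varepsilon}$. On the other hand, known methods from the theory of $F$-singularities rule out covering families of this kind when $p\geq d^2-2d$ (Proposition \ref{converse}). So for this source of excess points, the threshold is quadratic in the degree, not linear. We do not prove (\ref{manin}) beyond that threshold, and our examples say nothing about general hypersurfaces or about number fields.

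\subsection{Comparison to Characteristic Zero}
Over a number field, Lehmann, Sengupta and Tanimoto \cite{LST} proved that the subvarieties and covers whose geometric invariants predict too many points together contribute only a thin set. So no argument like ours can work there. Our equation does borrow a feature from the example in \cite{BT}: it is fibered in diagonal hypersurfaces whose coefficients are free variables, so the coefficients can be chosen to make a fiber special.

\subsection{Comparison to Earlier Examples in Prime Characteristic}
Beheshti, Lehmann, Riedl and Tanimoto \cite{BLRT} found weak del Pezzo surfaces in small characteristic with covering families of rational curves of more than the expected dimension. There the excess is explained by inseparable covers, so it is thin in our sense. See \cite{LT} for a survey of Manin's conjecture in characteristic $p$.

The source of our subvarieties is classical. Shioda proved that the Fermat surface of degree $p+1$ is unirational, by extracting a $p$-th root of a parameter, and deduced the same for degrees dividing $p+1$ by raising the coordinates to a power \cite{Shioda}; see also \cite{SK}. We use both devices. Applied to a Fermat hypersurface of degree less than $p$, however, they give only a thin set of points, since the ratios of the coordinates are all perfect powers. The new work here is to twist the construction so that no such constraint survives.

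\section{Background on Heights and Thin Sets}

In this section $K$ is a global function field of characteristic $p$, with normalized absolute values $|\cdot|_v$ and completions $K_v$. The {\bf height} of $x=(x_0:\dots:x_k)\in\PP^k(K)$ is $H(x)=\prod_v\max_i|x_i|_v$. If a morphism $\varphi$ of projective spaces is given by forms of degree $m$, then $H(\varphi(x))\ll H(x)^m$. For $k\geq 1$, the function field version of Schanuel's theorem (\cite[\S 2.5]{SerreMW}, \cite{Wan}) gives
\begin{equation}\label{schanuel}
\#\{x\in\PP^k(K)\mid H(x)\leq B\}\asymp B^{k+1}\qquad\text{as }B\to\infty.
\end{equation}
On a smooth Fano hypersurface of degree $d$ in $\PP^n$, an anticanonical height is $H^{n+1-d}$. This accounts for the exponent in (\ref{manin}).

Varieties are integral, but need not be geometrically integral.

\begin{definition}\label{thin}
Let $X$ be a variety over $K$. A subset of $X(K)$ is {\bf thin} if it is contained in a finite union of sets of the following two kinds:
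\begin{enumerate}
\item $W(K)$, where $W\subsetneq X$ is closed;
\item $f(Y(K))$, where $f:Y\to X$ is a dominant morphism of varieties and $K(Y)$ is a finite extension of $K(X)$ of degree at least two.
\end{enumerate}
\end{definition}

We do not ask that $f$ be separable. Doing so would give fewer thin sets, and a weaker Theorem \ref{main}.

\begin{lemma}\label{pullback}
Let $\varphi:U\to X$ be a dominant morphism of varieties such that $K(X)$ is algebraically closed in $K(U)$. If $Z\subset X(K)$ is thin, then so is its preimage in $U(K)$.
\end{lemma}

\begin{proof}
This is clear for sets of the first kind. Let $f:Y\to X$ be as in Definition \ref{thin}(2). After removing a proper closed set from $X$, we may assume that $f$ is finite. A point of $U(K)$ mapping into $f(Y(K))$ lifts to a $K$-point of $Y\times_XU$, and hence to a $K$-point of one of its irreducible components $Y'$, taken with reduced structure. Each $Y'$ is finite over $U$. No $Y'$ maps birationally onto $U$, for this would embed $K(Y)$ in $K(U)$ over $K(X)$. So the image of each $Y'(K)$ is thin.
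\end{proof}

The next lemma is well known over number fields \cite[\S 3.5]{SerreGalois}. We give a proof that includes inseparable covers.

\begin{lemma}\label{avoid}
Let $Z\subset\A^r(K)$ be thin. Then there are a finite nonempty set $S$ of places and a nonempty open set $\Omega\subset\prod_{v\in S}K_v^r$ containing no point of $Z$.
\end{lemma}

\begin{proof}
Write $u=(u_1,\dots,u_r)$ for the coordinates, and let $f:Y\to\A^r$ be as in Definition \ref{thin}(2). There is an element $\theta\in K(Y)\setminus K(u)$ which either is separable over $K(u)$ or satisfies $\theta^p\in K(u)$. Multiplying $\theta$ by a polynomial, we may assume that its minimal polynomial $P(u,T)$ lies in $K[u][T]$. The locus where $\theta$ is not regular has dimension less than $r$. So outside a proper closed set, every $u\in f(Y(K))$ has the property that $P(u,T)$ has a root in $K$.

Thus $Z$ is contained in a finite union of zero sets of nonzero polynomials and of sets
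$$
Z_P=\{u\in K^r\mid P(u,T)\text{ has a root in }K\}.
$$
It is enough to show that each of these misses a nonempty open subset of $K_v^r$ for infinitely many $v$, since we can then use a different place for each. For the zero set of a polynomial, any place will do.

Suppose that $P$ is separable. By Hilbert's irreducibility theorem \cite[Ch.~13]{FJ}, there is $u^0\in K^r$ such that $P(u^0,T)$ is irreducible and separable. A transitive group on at least two letters contains an element without fixed points. So by Chebotarev's theorem \cite[Ch.~6]{FJ}, there are infinitely many places $v$ at which $P(u^0,T)$ is integral and has no root in the residue field. For $u$ close to $u^0$ in $K_v^r$, the monic polynomial $P(u,T)$ has the same reduction, and so has no root in $K_v$.

Suppose instead that $P=T^p-h(u)$, where $h\in K[u]$ is not a $p$-th power. Choose a separating element $t$ of $K$, and let $D=d/dt$. The kernel of $D$ is $K^p$, and $D$ extends continuously to every $K_v$. For $u\in K^r$ we have $D(h(u))=\Psi(u,Du)$, where
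$$
\Psi(u,u')=h^D(u)+\sum_i\frac{\partial h}{\partial u_i}(u)\,u_i'
$$
and $h^D$ is obtained by applying $D$ to the coefficients of $h$. The polynomial $\Psi$ is nonzero because $h$ is not a $p$-th power. The pairs $(u,Du)$ are Zariski dense in $\A^{2r}$, since $D(\xi^p+t\eta^p)=\eta^p$ and $K^p$ is infinite. So for every $v$, the open set $\{u\in K_v^r\mid D(h(u))\neq 0\}$ is nonempty. It misses $Z_P$.
\end{proof}

\begin{lemma}\label{count}
Let $k\geq1$, let $S$ be a finite set of places, and let $\Omega\subset\prod_{v\in S}K_v^k$ be open and nonempty. Then
$$
\#\{\beta\in K^k\cap\Omega\mid H(1:\beta)\leq B\}\gg B^{k+1}\qquad\text{as }B\to\infty.
$$
\end{lemma}

\begin{proof}
View $\Omega$ as an open subset of the compact space $\prod_{v\in S}\PP^k(K_v)$. The group $\prod_{v\in S}\GL_{k+1}(K_v)$ acts transitively on this space, and $\GL_{k+1}(K)$ is dense in it by weak approximation. So the space is covered by finitely many sets $g^{-1}\Omega$ with $g\in\GL_{k+1}(K)$. Each such $g$ changes heights by a bounded factor, and the lemma follows from (\ref{schanuel}).
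\end{proof}

\section{Veronese Varieties from Frobenius Forms}\label{construction}

In this section and the next, $K$ can be any field of characteristic $p$. We keep the remaining hypotheses of Theorem \ref{main} and put $e=d-1$, so that $me=p+1$. We divide the indices $1,\dots,3s$ into $s$ blocks of three, and rewrite (\ref{equation}) as
$$
F=\sum_{\nu=1}^{s}\sum_{j=1}^{3}a_{\nu j}\,x_{\nu j}^{e}+G(a,y).
$$

\begin{theorem}\label{family}
There are a nonempty open set $V\subset\A^{7s+\ell+1}_K$ and a morphism
$$
\varphi:V\times\PP^{s-2}\longrightarrow X
$$
with the following property. For each $b\in V$, the map $\varphi_b:\PP^{s-2}\to X$ is given by forms of degree $m$, and each of its geometric fibers has at most $m^{s-2}$ points.
\end{theorem}

Although $F$ has degree less than $p$, a substitution of $m$-th powers will turn it into a diagonal form of degree $p+1$. This is a {\bf Frobenius form} in the terminology of \cite{KKPSSVW}: a form $\sum A_{ij}z_i^pz_j$, with matrix $A$. A linear substitution with matrix $g$ yields the Frobenius form with matrix $(g^{[p]})^{tr}Ag$, where $g^{[p]}$ is obtained by raising each entry to the $p$-th power \cite[\S 5]{KKPSSVW}. So it takes very few conditions for such a form to vanish on a linear space. We need one explicit instance.

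\begin{lemma}\label{linear}
Let $\alpha_{\nu j},\zeta_{\nu j},\gamma_\nu,g,\tau$ be elements of a ring of characteristic $p$ such that, for each $\nu$,
\begin{equation}\label{blocks}
\sum_j\alpha_{\nu j}=0\qquad\text{and}\qquad\sum_j\alpha_{\nu j}\zeta_{\nu j}=\gamma_\nu^p.
\end{equation}
Put
\begin{equation}\label{deltaC}
\delta_\nu=\sum_j\alpha_{\nu j}\zeta_{\nu j}^p\qquad\text{and}\qquad C=g+\sum_{\nu,j}\alpha_{\nu j}\zeta_{\nu j}^{p+1}.
\end{equation}
Then, as polynomials in $\beta_0,\dots,\beta_s$,
\begin{equation}\label{identity}
g\beta_0^{p+1}+\sum_{\nu,j}\alpha_{\nu j}(\zeta_{\nu j}\beta_0+\beta_\nu)^{p+1}
=C\beta_0^{p+1}+\beta_0^p\sum_{\nu}\delta_\nu\beta_\nu+\beta_0\Big(\sum_\nu\gamma_\nu\beta_\nu\Big)^p.
\end{equation}
In particular, this form vanishes on the linear space
\begin{equation}\label{twoeq}
\sum_{\nu=1}^s\gamma_\nu\beta_\nu=\tau\beta_0,\qquad\sum_{\nu=1}^s\delta_\nu\beta_\nu=-(\tau^p+C)\beta_0.
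\end{equation}
\end{lemma}

\begin{proof}
We have
$$
(\zeta\beta_0+\beta_\nu)^{p+1}=\zeta^{p+1}\beta_0^{p+1}+\zeta^p\beta_0^p\beta_\nu+\zeta\beta_0\beta_\nu^p+\beta_\nu^{p+1}.
$$
Take $\zeta=\zeta_{\nu j}$, multiply by $\alpha_{\nu j}$, and sum over $j$. By (\ref{blocks}), the last terms cancel and the third terms add up to $\beta_0\gamma_\nu^p\beta_\nu^p$. Summing over $\nu$ gives (\ref{identity}). On the space (\ref{twoeq}), the right side equals $\big(C-(\tau^p+C)+\tau^p\big)\beta_0^{p+1}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{family}]
Name the coordinates on $\A^{7s+\ell+1}$
\begin{equation}\label{coords}
\alpha_{\nu1},\ \alpha_{\nu2},\ \zeta_{\nu1},\ \gamma_\nu,\ c_{\nu1},\ c_{\nu2},\ c_{\nu3}\quad(1\leq\nu\leq s),\qquad\eta_1,\dots,\eta_\ell,\qquad\tau.
\end{equation}
Define rational functions
\begin{equation}\label{derived}
\alpha_{\nu3}=-\alpha_{\nu1}-\alpha_{\nu2},\qquad
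\zeta_{\nu2}=\frac{\gamma_\nu^p-\alpha_{\nu1}\zeta_{\nu1}}{\alpha_{\nu2}},\qquad
\zeta_{\nu3}=0,\qquad
g=G\big((\alpha_{\nu j}c_{\nu j}^{-e}),\eta\big).
\end{equation}
Then (\ref{blocks}) holds. Define $\delta_\nu$ and $C$ by (\ref{deltaC}), and put $\Delta=\gamma_1\delta_2-\gamma_2\delta_1$. This function is not zero: when $\zeta_{\nu1}=0$ and $\alpha_{\nu2}=1$ for all $\nu$, it becomes $\gamma_1\gamma_2^{p^2}-\gamma_2\gamma_1^{p^2}$. Let $V$ be the open set where $\Delta$ and all of the $\alpha_{\nu j}$ and $c_{\nu j}$ are nonzero.

Give $\PP^{s-2}$ the coordinates $\beta_0,\beta_3,\dots,\beta_s$. Over $V$, the equations (\ref{twoeq}) determine $\beta_1$ and $\beta_2$ as linear forms in these. Define $\varphi$ by
\begin{equation}\label{phi}
a_{\nu j}=\alpha_{\nu j}c_{\nu j}^{-e}\,\beta_0^m,\qquad
x_{\nu j}=c_{\nu j}(\zeta_{\nu j}\beta_0+\beta_\nu)^m,\qquad
y_l=\eta_l\,\beta_0^m.
\end{equation}
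Since $me=p+1$ and $md=m+p+1$, substituting (\ref{phi}) into $F$ gives $\beta_0^m$ times the left side of (\ref{identity}). This is zero by Lemma \ref{linear}.

Finally, the coordinates $a_{11},x_{33},\dots,x_{s3}$ are unit multiples of $\beta_0^m,\beta_3^m,\dots,\beta_s^m$. So $\varphi$ is a morphism, and the fibers of $\varphi_b$ have at most $m^{s-2}$ points.
\end{proof}

\section{Absence of Intermediate Covers}

We now show that the family just constructed cannot be accounted for by any cover of $X$.

\begin{theorem}\label{closed}
The morphism $\varphi$ defined by (\ref{phi}) is dominant, and $K(X)$ is algebraically closed in $K(V\times\PP^{s-2})$.
\end{theorem}

To prove this, we build the function field of $V\times\PP^{s-2}$ a second time, starting from $X$. Let $E=K(a,x,y)$ be the function field of the affine cone over $X$. It has transcendence degree $6s+\ell-1$ over $K$, and is purely transcendental over $K(X)$. Put
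$$
\mu_{\nu j}=a_{\nu j}x_{\nu j}^e\in E^{\times}.
$$
For each $\nu$, let $\Sigma_\nu\subset\A^3_E$ be the surface
\begin{equation}\label{cone}
\mu_{\nu1}w_{\nu1}^{p+1}+\mu_{\nu2}w_{\nu2}^{p+1}+\mu_{\nu3}w_{\nu3}^{p+1}=0.
\end{equation}
It is the cone over a smooth plane curve, so it is geometrically integral. Let $E'$ be the function field of $\Sigma_1\times_E\dots\times_E\Sigma_s$. This product is also geometrically integral, so $E'$ is separable over $E$, and $E$ is algebraically closed in $E'$. Finally, put
$$
A_\nu=\sum_j\mu_{\nu j}w_{\nu j}^p\in E'\qquad\text{and}\qquad L=E'\big(A_1^{1/p},\dots,A_s^{1/p}\big).
$$
We write $\Omega_E$ for the module of differentials of $E$ over $\FF_p$.

\begin{lemma}\label{independent}
The $3s$ differentials $d\mu_{\nu j}$ are linearly independent in $\Omega_E$.
\end{lemma}

\begin{proof}
It suffices to check this in the quotient $\Omega_{E/K}$, which is the vector space on the symbols $da_{\nu j},dx_{\nu j},dy_l$ modulo the single relation $dF$. Because $p$ does not divide $e$, we may replace the $dx_{\nu j}$ by the $d\mu_{\nu j}$ in this list of symbols. The relation then reads $\sum d\mu_{\nu j}+dG$, where $dG$ is a combination of the $da_{\nu j}$ and $dy_l$. So we need only see that this combination is not zero.

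The form $G$ is nonzero, since otherwise $X$ would be singular where all the $x_{\nu j}$ vanish. As $d<p$, some partial derivative of $G$ is nonzero. It has smaller degree than $F$, so it remains nonzero in $E$.
\end{proof}

\begin{lemma}\label{noconstants}
The field $E$ is algebraically closed in $L$.
\end{lemma}

\begin{proof}
Let $\lambda\in L$ be algebraic over $E$. Then $h=\lambda^p$ lies in $E'$ and is algebraic over $E$, so $h\in E$. Also, $h$ is a polynomial in $A_1,\dots,A_s$ with coefficients in $(E')^p$. Hence in $\Omega_{E'}$ we have
\begin{equation}\label{dh}
dh=\sum_\nu\lambda_\nu\,dA_\nu=\sum_{\nu,j}\lambda_\nu w_{\nu j}^p\,d\mu_{\nu j}
\end{equation}
for some $\lambda_\nu\in E'$.

Since $E'$ is separable over $E$, the map $\Omega_E\otimes_EE'\to\Omega_{E'}$ is injective. By Lemma \ref{independent}, the $d\mu_{\nu j}$ are part of a basis of $\Omega_E$. Comparing coefficients in (\ref{dh}) with respect to this basis shows that $\lambda_\nu w_{\nu j}^p\in E$ for all $\nu$ and $j$. If some $\lambda_\nu$ were nonzero, then $(w_{\nu1}/w_{\nu2})^p$ would lie in $E$. But $w_{\nu1}/w_{\nu2}$ is a nonconstant function on the plane curve (\ref{cone}). So every $\lambda_\nu$ is zero, and $dh=0$ in $\Omega_E$. This means that $h\in E^p$, that is, $\lambda\in E$.
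\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
By Lemma \ref{noconstants}, $K(X)$ is algebraically closed in $L$. It remains to identify $L$ with the function field of $V\times\PP^{s-2}$, in such a way that $\varphi$ induces the inclusion $K(X)\subset L$.

Set $\beta_0=1$, and define the following elements of $L$:
$$
\alpha_{\nu j}=\mu_{\nu j}w_{\nu j}^{p+1},\qquad
c_{\nu j}=x_{\nu j}w_{\nu j}^m,\qquad
\eta_l=y_l,\qquad
\gamma_\nu=A_\nu^{1/p},
$$
$$
\beta_\nu=w_{\nu3}^{-1},\qquad
\zeta_{\nu j}=w_{\nu j}^{-1}-\beta_\nu,\qquad
\tau=\sum_\nu\gamma_\nu\beta_\nu.
$$
We check that they satisfy the relations of Section \ref{construction}. The equations (\ref{phi}) follow at once from $me=p+1$. By (\ref{cone}) we have $\sum_j\alpha_{\nu j}=0$, and therefore
$$
\sum_j\alpha_{\nu j}\zeta_{\nu j}=\sum_j\alpha_{\nu j}w_{\nu j}^{-1}=A_\nu=\gamma_\nu^p.
$$
So (\ref{blocks}) and (\ref{derived}) hold, with $g=G(a,y)$. Define $\delta_\nu$ and $C$ by (\ref{deltaC}). In the same way,
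$$
\delta_\nu=\sum_j\alpha_{\nu j}w_{\nu j}^{-p}=\sum_j\mu_{\nu j}w_{\nu j}\neq0.
$$
The first equation in (\ref{twoeq}) is the definition of $\tau$. The left side of (\ref{identity}) equals $F(a,x,y)=0$, which gives the second.

We claim that $\Delta=\gamma_1\delta_2-\gamma_2\delta_1$ is nonzero in $L$. If not, then $A_1/\delta_1^p=A_2/\delta_2^p$. The two sides lie in the function fields of $\Sigma_1$ and $\Sigma_2$, which are linearly disjoint over $E$. So their common value $\kappa$ lies in $E$, and
$$
\sum_j\big(\mu_{1j}-\kappa\mu_{1j}^p\big)w_{1j}^p=0.
$$
No nonzero form of degree $p$ vanishes on the integral surface $\Sigma_1$ of degree $p+1$. Thus $\mu_{1j}=\kappa\mu_{1j}^p$ for each $j$, which forces $\mu_{11}/\mu_{12}\in\FF_p$. This contradicts Lemma \ref{independent}, and proves the claim.

Now let $L_0\subset L$ be the field generated over $K$ by the elements named in (\ref{coords}) together with $\beta_3,\dots,\beta_s$. By (\ref{derived}) and (\ref{deltaC}), it contains $C$ and all the $\alpha_{\nu j}$, $\zeta_{\nu j}$ and $\delta_\nu$. Since $\Delta\neq0$, it contains $\beta_1$ and $\beta_2$ by (\ref{twoeq}). So it contains each $w_{\nu j}=(\zeta_{\nu j}+\beta_\nu)^{-1}$, and it contains $E$ by (\ref{phi}). Hence $L_0=L$.

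We have generated $L$ by $(7s+\ell+1)+(s-2)=8s+\ell-1$ elements. The transcendence degree of $L$ over $K$ is $(6s+\ell-1)+2s$, the same number. So these generators are algebraically independent, and they identify $L$ with the function field of $V\times\PP^{s-2}$. By (\ref{phi}), the inclusion $K(X)\subset L$ is the one induced by $\varphi$.
\end{proof}

\begin{remark}
Blocks of size two would also produce Veronese varieties, but not Theorem \ref{closed}. The relation (\ref{cone}) would then make $-\mu_{\nu1}/\mu_{\nu2}$ a $(p+1)$-th power, and all the resulting points would lie in one thin set.
\end{remark}

\begin{remark}
The extension $L/E$ is not separable, because $\sum_jw_{\nu j}^p\,d\mu_{\nu j}=d(\gamma_\nu^p)$ vanishes in $\Omega_L$. However, the differential that is killed moves with the point $w$ in the fiber. This is why the inseparability of $\varphi$ does not come from an inseparable cover of $X$.
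\end{remark}

\section{Lower Bounds on the Number of Rational Points}\label{counting}

We return to a global function field $K$, and combine the last three sections.

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z\subset X(K)$ be thin. Put $r=7s+\ell+1$, and identify $\A^{s-2}$ with the chart $\beta_0=1$ of $\PP^{s-2}$. Let $Z'\subset K^r\times K^{s-2}$ be the set of pairs $(b,\beta)$ such that either $b\notin V$ or $\varphi_b(\beta)\in Z$. By Theorem \ref{closed} and Lemma \ref{pullback}, the set $Z'$ is thin.

By Lemma \ref{avoid}, there are a finite set $S$ of places and nonempty open sets
$$
\Omega_1\subset\prod_{v\in S}K_v^r\qquad\text{and}\qquad\Omega_2\subset\prod_{v\in S}K_v^{s-2}
$$
such that $\Omega_1\times\Omega_2$ contains no point of $Z'$. Both contain $K$-points, by weak approximation. Fix $b\in K^r\cap\Omega_1$. Then $b\in V(K)$, and
$$
\varphi_b(\beta)\in X(K)\setminus Z\qquad\text{for all }\beta\in K^{s-2}\cap\Omega_2.
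$$

By Theorem \ref{family}, there is a constant $c$ such that $H(\varphi_b(\beta))\leq c\,H(1:\beta)^m$. By Lemma \ref{count} with $k=s-2$, the number of $\beta\in K^{s-2}\cap\Omega_2$ with $H(1:\beta)\leq(B/c)^{1/m}$ is $\gg B^{(s-1)/m}$. Their images have height at most $B$, and at most $m^{s-2}$ of them share the same image. Therefore $N(X\setminus Z,B)\gg B^{(s-1)/m}$.
\end{proof}

\begin{remark}
The lower bound does not use the Fano condition. So for every $X$ as in Theorem \ref{main}, the set $X(K)$ is not thin, even when $X$ is of general type. Nor does it require the coefficients of $G$ to be constant.
\end{remark}

\section{Covering Families and the Size of the Characteristic}\label{geometry}

We close with a consequence for rational curves, and with upper and lower bounds on the characteristics in which such covering families occur.

\subsection{Rational Curves}
The space $\Mor_\delta(\PP^1,X)$ of morphisms of degree $\delta$ to a smooth hypersurface has expected dimension $\delta(n+1-d)+n-1$. In characteristic zero, any component whose curves sweep out $X$ has exactly this dimension, because its general member is free. The hypothesis $p>d$ does not preserve this property.

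\begin{corollary}\label{curves}
Let $X$ be a smooth hypersurface as in Theorem \ref{main}, but defined over an algebraically closed field of characteristic $p$. Assume that $1\leq n+1-d<\frac{s-1}{m}$. Then for all large $r$, the space $\Mor_{mr}(\PP^1,X)$ has a component of more than the expected dimension whose curves sweep out a dense subset of $X$.
\end{corollary}

\begin{proof}
Composition with $\varphi$ maps the irreducible variety $V\times\Mor_r(\PP^1,\PP^{s-2})$ into some component of $\Mor_{mr}(\PP^1,X)$. The curves in this component sweep out a dense set, by Theorem \ref{closed}. For fixed $b$, composition with the finite map $\varphi_b$ has finite fibers. So the component has dimension at least $(s-1)(r+1)-1$, which exceeds $mr(n+1-d)+n-1$ for large $r$.
\end{proof}

\subsection{Large Characteristic}
Take $n=d$ and $s=\lfloor(d+1)/6\rfloor$. Then Theorem \ref{main} gives a counterexample to (\ref{manin}) whenever
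\begin{equation}\label{range}
p=m(d-1)-1\text{ is prime},\qquad m\geq2,\qquad d\geq 6m+11.
\end{equation}
These inequalities allow $p$ to be roughly as large as $d^2/6$.

\begin{proposition}\label{largep}
For every $\varepsilon>0$, there are infinitely many triples $(p,m,d)$ satisfying (\ref{range}) with $p>d^{2-\varepsilon}$.
\end{proposition}

\begin{proof}
Fix a small $\sigma>0$. By the Bombieri--Vinogradov theorem \cite[Theorem 17.1]{IK}, for all large $x$ there are an integer $m\in[x^{1/2-\sigma},2x^{1/2-\sigma}]$ and a prime $p\in(x,2x]$ with $p\equiv-1\pmod m$. Put $d=1+(p+1)/m$. Then $\frac12x^{1/2+\sigma}\leq d\leq3x^{1/2+\sigma}$. So (\ref{range}) holds for large $x$, and $p>d^{2-\varepsilon}$ if $\sigma$ is small enough.
\end{proof}

The exponent two cannot be raised by any construction of this type.

\begin{proposition}\label{converse}
Let $X\subset\PP^n$ be a smooth hypersurface of degree $4\leq d\leq n$ over an algebraically closed field $k$ of characteristic $p>d$. Assume that
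\begin{equation}\label{bound}
(p-d+1)(n+1-d)>d(d-3),
\end{equation}
as is always the case when $p\geq d^2-2d$. Let $\pi:\mathcal Y\to T$ be a smooth projective morphism of varieties with connected fibers, and let $f:\mathcal Y\to X$ be a dominant morphism which is finite on each fiber $Y_t$. Then $\omega_{Y_t}\otimes f^*\omega_X^{-1}$ has a nonzero section for every $t\in T(k)$.
\end{proposition}

For a family of maps $\PP^{s-2}\to X$ given by forms of degree $m$, the conclusion says that $\frac{s-1}{m}\leq n+1-d$. So such a family cannot contradict (\ref{manin}).

The proof assembles known ideas. The first step is the Jacobian ideal argument of Fedder and Watanabe \cite{FW}, in the form used by Bhatt and Singh \cite{BhattSingh}. The second uses the following special case of the results of \cite{BST}: if $f:Y\to X$ is a proper, surjective, generically finite morphism from a normal variety to a smooth variety over $k$, then the trace map $f_*\omega_Y\to\omega_X$ is surjective, whether or not $f$ is separable.

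\begin{proof}
Put $i=n+1-d$, so that $\omega_X=\OO_X(-i)$. Let $F$ be the equation of $X$.

We first show that the Frobenius map $H^{n-1}(X,\OO_X(-r))\to H^{n-1}(X,\OO_X(-pr))$ is injective for all $r\geq i$. The module $\mathsf H=\bigoplus_jH^n(\PP^n,\OO(j))$ has a basis of Laurent monomials with all exponents negative, and the partial derivatives act on it. The group $H^{n-1}(X,\OO_X(-r))$ is the annihilator of $F$ in $\mathsf H_{-r-d}$. Under this identification Frobenius is $\xi\mapsto F^{p-1}\xi^{[p]}$, where $\xi^{[p]}$ is obtained by raising each term of $\xi$ to the $p$-th power.

Suppose that some $\xi\neq0$ is in the kernel. Let $j$ be least with $F^j\xi^{[p]}=0$, so that $1\leq j\leq p-1$. All partial derivatives of $\xi^{[p]}$ are zero. So differentiating shows that the nonzero element $\theta=F^{j-1}\xi^{[p]}$ is annihilated by the partial derivatives of $F$. These form a regular sequence, so the ideal they generate contains all forms of degree greater than $(n+1)(d-2)$. But a nonzero element of $\mathsf H_{-n-1-c}$ is not annihilated by all forms of degree $c$. Hence
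$$
-(n+1)(d-1)\leq\deg\theta=(j-1)d-p(r+d)\leq-pi-2d.
$$
Since $n+1=i+d$, this rearranges to $(p-d+1)i\leq d(d-3)$, contradicting (\ref{bound}).

Next, let $f:Y\to X$ be any surjective, generically finite morphism from a normal projective variety. Since the trace map is surjective, Serre vanishing shows that $H^0(Y,\omega_Y\otimes f^*\OO_X(r))\to H^0(X,\omega_X(r))$ is surjective for large $r$. Dually, $f^*$ is injective on $H^{n-1}(X,\OO_X(-r))$ for large $r$. Let $\xi$ be a nonzero element of $H^{n-1}(X,\omega_X)$. By the first step, none of its Frobenius iterates is zero, so a high iterate has nonzero pullback. As pullback commutes with Frobenius, $f^*\xi\neq0$. By duality on $Y$,
\begin{equation}\label{section}
H^0(Y,\omega_Y\otimes f^*\omega_X^{-1})\neq0.
\end{equation}

Now consider the family $\mathcal Y$. By semicontinuity, it is enough to find one $t$ as required in each nonempty affine open subset of $T$. So assume that $T$ is affine, and put $c=\dim\mathcal Y-\dim X$. If $c>0$, choose a point $z\in\mathcal Y$ at which the fiber of $f$ has dimension $c$. No component of that fiber through $z$ is contracted by $\pi$. So there is a function on $T$ that vanishes at $\pi(z)$ but on none of these components. Let $T'$ be a component of its zero set containing $\pi(z)$. Then $\pi^{-1}(T')$ is irreducible of dimension $\dim\mathcal Y-1$, and the fiber of its map to $X$ has dimension at most $c-1$ at $z$. So it still dominates $X$.

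Repeating this and then shrinking the base, we may assume that $f$ is generically finite and that $T$ is smooth. Choose a normal projective variety $Y$ containing $\mathcal Y$ as an open set, to which $f$ extends. A nonzero section as in (\ref{section}) is nonzero on some fiber $Y_t$, and $\omega_Y$ restricts to $\omega_{Y_t}$ there.
\end{proof}

\end{document}
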